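\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bS}{\mathbf S}
\newcommand{\bv}{\mathbf v}
\newcommand{\bu}{\mathbf u}
\newcommand{\bh}{\mathbf h}
\newcommand{\sD}{\mathsf D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title{Finite time curvature blow-up for 2d water waves with vorticity}
\author{Claude}
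\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two dimensional gravity water waves of infinite depth which carry point vortices or smooth compactly supported vorticity. Near every analytic solution that loses the Taylor sign transversally, we find smooth initial data satisfying the strong Taylor sign condition for which the curvature of the surface becomes infinite in finite time. The surface does not touch itself, and the vorticity stays away from it. The solution is unique among smooth solutions, also after the Taylor sign has changed. As applications, an arbitrarily weak vortex pair rising under an almost flat surface can cause blow-up, and so can a smooth vortex with arbitrarily small energy. We also show that the approximation of concentrated vortices by point vortices, which is valid in a fixed domain, can fail under a free surface.
\end{abstract}

\maketitle

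\section{Introduction}

This paper concerns singularities of a two dimensional ideal fluid which has a free surface and carries vorticity. The fluid has infinite depth and fills a region $\Omega(t)\subset\C$ below a curve $\Sigma(t)$. With unit density, unit gravity and no surface tension, the velocity $v$ and the pressure $P$ satisfy
\begin{equation}\label{euler}
\begin{cases}
v_t+v\cdot\nabla v=-\nabla P-(0,1),\quad \operatorname{div}v=0,\quad \operatorname{curl}v=\omega&\text{in }\Omega(t),\\
P=0,\quad (1,v)\text{ is tangent to }(t,\Sigma(t))&\text{on }\Sigma(t).
\end{cases}
\end{equation}
The vorticity $\omega$ is either a smooth function with compact support in $\Omega(t)$, or a finite sum of point vortices, each of which moves with the regular part of $v$.

The Sobolev theory of \eqref{euler} rests on the \emph{strong Taylor sign condition} $-\partial P/\partial\mathbf n\ge c_0>0$ on $\Sigma(t)$. Vorticity can destroy this condition during the evolution. We show that the surface itself can then become singular.

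\subsection{Historical results}

\subsubsection{Well-posedness and long time behavior}
For irrotational flows, Wu \cite{Wu97} proved that the strong Taylor sign condition is automatic and deduced local well-posedness. Small localized data give almost global \cite{Wu09} and in fact global solutions \cite{IP,AD,IT}. With smooth vorticity the condition has to be assumed \cite{Li,ZZ}, and Ebin \cite{Eb} gave examples of ill-posedness without it.

Su \cite{Su20} proved local well-posedness with point vortices under the same condition. He also obtained a lifespan of order $\epsilon^{-2}$ for waves of size $\epsilon$ above a weak vortex pair moving downward. Su, Su and Wang \cite{SSW} recently proved global existence for localized waves above a retreating pair.

\subsubsection{Loss of the Taylor sign}
In \cite{Su20} it is shown that the sign can be negative when a vortex is near the surface, and it is suggested that a rising pair leads to this situation. Su confirmed this in \cite{Su23}, which is the closest earlier work. There the system is solved in Gevrey-2 spaces, and solutions are constructed whose Taylor coefficient changes sign. These solutions are smooth on the whole time interval considered, and their uniqueness is proved in the Gevrey class.

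\subsubsection{Singularities}
Smooth water waves can touch themselves in finite time \cite{CCFGG,CS}, with bounded curvature. Other constructions start from surfaces that already have corners \cite{CEG}, concern collapsing cavities \cite{CWW,LY}, or are self-similar flows with surface tension \cite{Cap}. We refer to \cite{LP} for the search for local singularities of potential flows. Curvature singularities in an unstable regime are known for vortex sheets \cite{DR,CO}. For the Muskat problem, Castro, C\'ordoba, Fefferman and Gancedo \cite{CCFG} found solutions that begin in the stable regime, leave it, and then lose regularity. Our first theorem is a result of this kind for \eqref{euler}.

\subsection{Governing equation for the free boundary}
We use Riemann mapping variables, following \cite{Wu97,Su20,HIT}. The vorticity is the push-forward $\omega(t)=X(t)_\#\mu$ of a fixed measure $\mu$ on a set $\sD$. The map $X(t)$ belongs to a Banach space $\cB$, and there are two cases.
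\begin{itemize}
\item[(P)] $\sD$ is finite, $\mu$ has masses $\lambda_j$, $X=(z_j)$, and $\cB=\C^{\sD}$.
\item[(S)] $\sD$ is a closed disc, $\mu$ has a smooth density with support in its interior, and $\cB=C^{1,1/2}(\sD;\C)$.
\end{itemize}
Let $Z(t,\cdot)$ map the lower half plane conformally onto $\Omega(t)$, with $W=Z-\alpha\to0$ at infinity. Write $\bar v=F+K$, where $F$ is holomorphic in $\Omega(t)$ with trace $f=F(Z)$:
\[
K(z)=\frac1{2\pi i}\int\frac{d\mu}{z-X},\qquad F(z)=\frac1{2\pi i}\int_\R\frac{fZ_\alpha}{z-Z}\,d\alpha .
\]
The vorticity moves by $X_t=V(X)+\bar F(X)$. Here $V(X)=\bar K(X)$, with the self-interaction omitted in case (P). After symmetrizing, the time derivative of $K$ away from the vorticity is
\begin{equation}\label{Kdot}
\dot K(z)=\frac1{2\pi i}\int\frac{\bar F(X)\,d\mu}{(z-X)^2}
+\frac1{8\pi^2}\iint\frac{X-X'}{\bar X-\bar X'}\,\frac{2z-X-X'}{(z-X)^2(z-X')^2}\,d\mu\,d\mu',
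\end{equation}
where the diagonal is omitted.

Let $\Pi_-$ and $\Pi_+$ be the projections onto negative and positive frequencies. A function $h$ on $\R$ is called \emph{holomorphic} if $h=\Pi_-h$. Put
\begin{gather*}
U=f+K(Z),\qquad Y=1/Z_\alpha,\qquad \Theta=\dot K(Z)+\bar UK'(Z),\\
b=2\Re\Pi_+(\bar UY),\qquad A_1=1-2\Im\Pi_+(\bar Uf_\alpha+Z_\alpha\Theta),\qquad A=A_1|Y|^2,
\end{gather*}
and $D_t=\partial_t+b\partial_\alpha$. The system for $\bS=(W,f,X)$ is
\begin{equation}\label{sys}
W_t=\bar U-bZ_\alpha,\qquad f_t=-bf_\alpha+i-iA_1Y-\Theta,\qquad X_t=V(X)+\bar F(X).
\end{equation}
The first equation says that $D_tZ=\bar U$. Since $D_t(K(Z))=\Theta$, the second says that $D_tU=i-iA_1Y$. This is the momentum equation on $\Sigma(t)$, with $-\partial P/\partial\mathbf n=A_1/|Z_\alpha|$. The real functions $b$ and $A_1$ are the ones that make $W_t$ and $f_t$ holomorphic. Indeed, \eqref{sys} gives
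\begin{equation}\label{holo}
W_t=Z_\alpha\Pi_-(\bar UY-U\bar Y),\qquad
Z_\alpha f_t=W_tf_\alpha+iW_\alpha-2\Pi_-\Re(\bar Uf_\alpha+Z_\alpha\Theta).
\end{equation}
Conversely, a solution of \eqref{sys} transports its vorticity, so $v_t+v\cdot\nabla v+(0,1)$ is a gradient. This gradient is normal to $\Sigma(t)$, and we recover \eqref{euler}.

Let $\|h\|_{\mathcal W}=\|h\|_{H^1}+\|\xi\hat h\|_{L^1}$, a norm which controls $C^1$, and let $\|\bS\|_{\mathcal S}=\|W\|_{\mathcal W}+\|f\|_{\mathcal W}+\|X\|_\cB$. We denote by $\cU$ the set of states for which $W,f\in\mathcal W$ are holomorphic, $Z$ is a chord-arc parametrization, and $X$ embeds $\sD$ into $\Omega$ (preserving orientation in case (S)). This set is open.

\begin{definition}
A solution $\bS\in C(I;\cU)$ of \eqref{sys} is \emph{regular} if $W,f\in C(I;H^N)$ for all $N$ and, in case \textup{(S)}, $X(t)\in C^\infty$. It is \emph{analytic} if moreover $e^{\nu|D|}(W,f)\in C(I;L^2)$ for some $\nu>0$.
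\end{definition}

It is enough to check $X(t)\in C^\infty$ at one time. The Jacobian of $X$ is independent of $t$, so the usual Schauder iteration between $X$, $\omega$ and $v$ applies.

\subsection{The main results}
Our hypothesis on a solution defined on $[0,T_0]$ is the following.
\begin{itemize}
\item[(H)] \underline{Transversal loss of the Taylor sign.} There is $t_0\in(0,T_0)$ such that $A_1>0$ on $[0,t_0)\times\R$, the function $A_1(t_0,\cdot)$ has a zero, and $D_tA_1<0$ at each of its zeros.
\end{itemize}

\begin{theorem}[Curvature blow-up]\label{main}
Let $\bS^0$ be an analytic solution satisfying \textup{(H)}, and let $T>t_0$ be close enough to $t_0$. For all $N\in\mathbb N$ and $\epsilon>0$ there is $\bS\in C([0,T];\cU)$, which is a regular solution on $[0,T)$, with the following properties.
\begin{itemize}
\item[(1)] The strong Taylor sign condition holds at $t=0$, and
\[
\sup_{t\le T}\|\bS-\bS^0\|_{\mathcal S}\le\epsilon,\qquad \sup_{t\le t_0}\|(W-W^0,f-f^0)\|_{H^N}\le\epsilon .
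\]
\item[(2)] The supremum of the absolute value of the curvature of $\Sigma(t)$ tends to $\infty$ as $t\uparrow T$.
\item[(3)] Every regular solution on an interval $[0,T']$ with initial value $\bS(0)$ has $T'<T$ and coincides with $\bS$.
\end{itemize}
\end{theorem}

Thus no smooth solution with these data reaches the time $T$. Up to that time the surface is a $C^1$ curve without self-intersections, and the vorticity keeps a positive distance from it. No smallness of $\bS^0$ is assumed.

Our second result treats a rising vortex pair.

\begin{theorem}[A rising pair]\label{pair}
Let $\lambda>0$, $H>h_*:=(\lambda/2\pi)^{2/3}$, $N\in\mathbb N$ and $\epsilon>0$. For all small $\delta>0$ there is a regular solution on an interval $[0,T)$, symmetric about the vertical axis and with two point vortices of strengths $\lambda_1=-\lambda_2=\lambda$, such that
\[
|z_1(0)+\delta+iH|\le\epsilon\delta,\qquad \|(W,f)(0)\|_{H^N}\le\epsilon,\qquad \sup_{t<T}\|W\|_{C^1}\le\epsilon .
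\]
The strong Taylor sign condition holds at $t=0$. Conclusions \textup{(2)} and \textup{(3)} of Theorem \ref{main} hold, and $|T/\delta-4\pi(H-h_*)/\lambda|\le\epsilon$.
\end{theorem}

\begin{remark}
Take $H=2$, then $\lambda$ small, then $\epsilon$ and $\delta$ small. The data then meet all hypotheses of the long time existence theorem \cite[Theorem 3]{Su20} except for the sign $\lambda<0$. So that sign cannot be dropped.
\end{remark}

Our third result treats smooth vorticity.

\begin{theorem}[Smooth vorticity]\label{smooth}
\textup{(a)} For all $N$ and $\epsilon>0$ there is a regular solution with $\omega\in C_c^\infty$ and $\sup_{t<T}\|W\|_{C^1}\le\epsilon$ which satisfies \textup{(2)} and \textup{(3)} of Theorem \ref{main}, and for which
\[
\|W\|_{H^N}+\|U\|_{H^N}+\|A_1-1\|_{H^N}+\|\omega\|_{L^1}+\|v\|_{L^2(\Omega)}\le\epsilon\quad\text{at }t=0 .
\]
\textup{(b)} There are $c,C>0$ and $\lambda>0$ with $\lambda^2<8\pi^2/3$ such that, for all small $\delta$, there is a regular solution satisfying \textup{(2)} and \textup{(3)} with $T\le C\delta^2$ and the following initial data. The vorticity is smooth and supported in $\{|z+i|\le C\delta\}$, and
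\[
0\le\omega\le C\delta^{-2},\qquad\int\omega=\lambda,\qquad\|(W,f)\|_{H^{1/\delta}}\le\delta,\qquad A_1\ge c .
\]
\end{theorem}

\begin{remark}
The data in \textup{(b)} converge to a point vortex of strength $\lambda$ at depth one under a flat surface. Since $\lambda^2<8\pi^2/3$, the limit satisfies the strong Taylor sign condition and has a local solution \cite[\S3.3 and Theorem 2]{Su20}. The lifespans of the approximations nevertheless tend to zero. Hence the justification of the point vortex model by Marchioro and Pulvirenti \cite[Chapter 4]{MP} does not extend to smooth solutions with a free surface without further hypotheses.
\end{remark}

\begin{remark}
The singularity forms after the Taylor sign has changed, so these theorems say nothing about irrotational flows, where the sign is always positive. The data are specially chosen, and we do not claim that they form an open set. In Theorem \ref{smooth} the vorticity is large in $L^\infty$.
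\end{remark}

\subsection{Strategy of proof}

\noindent\underline{Toy model.} At high frequencies a perturbation of the surface behaves like a solution of
\[
D_t^2w+A|D|w=\text{quadratic terms}.
\]
Suppose that $A\approx-\sigma^2$ along a particle path. A wave packet of frequency $k$ on this path grows like $e^{\sigma\sqrt k\,t}$. It can have large curvature at time $T$ and be smaller than every power of $k$ at each earlier time. We add infinitely many such packets, with rapidly increasing frequencies.

\smallskip
\noindent\underline{The difficulty.} Since $A\to1$ as $|\alpha|\to\infty$, the equation is elliptic on only a part of the surface. We therefore cannot solve it backward from a singular state, as is done in \cite{DR,CO}. Going forward, we must follow a packet for a time independent of $k$, while errors of higher frequency grow faster than the packet does.

\smallskip
\noindent\underline{The idea.} The square of the packet has frequency $2k$ and grows at the rate $2\sigma\sqrt k$. Free waves of that frequency grow at most at the rate $\sigma\sqrt{2k}$, provided that our particle is the most unstable one. A weight $\exp(\rho(t)(|\xi|+2k)/\sqrt k)$ with decreasing $\rho$ fits between these rates. It dominates the linear growth at every frequency, and it keeps the square of the packet small. The proof has four steps.
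\begin{itemize}
\item[Step 1.] We prove a linear estimate with this weight, with an almost sharp growth rate.
\item[Step 2.] We construct a packet which solves the linearized equation up to an error $e^{-ck}$.
\item[Step 3.] We insert the packet at a time $t_1$ just after $t_0$, and solve forward to $T$ and backward to $0$. The result is again an analytic solution on $[0,T]$, so the construction can be repeated.
\item[Step 4.] We prove uniqueness by a weighted virial estimate which allows $A$ to change sign.
\end{itemize}

Several ingredients have earlier sources. A decreasing radius of regularity is used as a dissipation in \cite{Su23}. Following an unstable mode in time dependent analytic norms goes back to M\'etivier \cite{Me}, and the comparison of growth rates is as in Grenier \cite{Gr}. The packet is a Gaussian beam \cite{Ra}. Successive layers at separated scales appear in \cite{BL,CMZ}. Step 4 adapts the convexity arguments of \cite{AN,Le}. The rising pair is the mechanism of \cite{Su20,Su23}.

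\subsection{Outline of the paper}
Section \ref{prelim} describes the linear and quadratic terms of \eqref{sys}. Section \ref{unique} proves uniqueness. Theorem \ref{main} is proved in \S\ref{blowup}, and Theorems \ref{pair} and \ref{smooth} in \S\ref{examples}.

\subsection{Notation and convention}
We write $D=-i\partial_\alpha$ and $\langle\xi\rangle=(1+\xi^2)^{1/2}$, so that $|D|h=ih_\alpha$ for holomorphic $h$. The norm $\|\cdot\|$ is that of $L^2(\R)$, and $\cA$ is the Wiener algebra, with norm $\|\hat h\|_{L^1}$. Variations of $\bS$ are written $\bv=(w,r,x)$, with $w$ and $r$ holomorphic. Constants $c,C$ and those implied by $\lesssim$ may depend on the solution being perturbed. They never depend on the frequency $k$.

\section{Preliminaries and basic analysis}\label{prelim}

We use one standard fact: $V$ is locally Lipschitz on the set of embeddings in $\cB$. In case (P) this is clear. In case (S), extend the maps to diffeomorphisms of the plane; the statement is then the basic estimate of the particle trajectory method \cite[\S4.1]{MB}. We write \eqref{sys} as
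\[
\bS_t=\cF(\bS)+(0,0,V(X)).
\]
By \eqref{Kdot}, $\cF$ depends on $X$ only through the functions $(Z-X)^{-1}$ and the bounded quotient $(X-X')/(\bar X-\bar X')$. In particular it is real analytic in $X$.

\subsection{Continuity of the coefficients}

\begin{lemma}\label{cont}
The functions $Y-1$, $b$, $b_\alpha$, $A_1-1$ and $D_tA_1$, the last computed from \eqref{sys}, depend continuously on $\bS\in\cU$, with values in $\cA$.
\end{lemma}

\begin{proof}
By Wiener's lemma, $Y-1\in\cA$ and $(Z-z)^{-1}\in\mathcal W$ for $z\notin\Sigma$, with continuous dependence. Hence $U,\Theta\in\mathcal W$ depend continuously on $\bS$. If $h$ is holomorphic, then in $\Pi_+(gh)$ the frequency of $g$ exceeds in modulus both that of $h$ and that of the product. Therefore
\[
\|\partial_\alpha\Pi_+(gh)\|_\cA+\|\Pi_+(gh_\alpha)\|_\cA\lesssim\|g_\alpha\|_\cA\|h\|_\cA .
\]
This controls $b$, $b_\alpha$, $A_1-1$ and $\partial_\alpha A_1$. By \eqref{sys}, $W_t,f_t\in\cA\cap L^2$ and $X_t\in\cB$ are then continuous in $\bS$. So are $U_t,\Theta_t\in\cA$; in the formula for $F_t$ one integrates the term with $W_{t\alpha}$ by parts. The remaining terms of $\partial_tA_1$ are $\Pi_+(\bar Uf_{t\alpha})$ and $\Pi_+(\Theta W_{t\alpha})$, and the displayed inequality applies to them.
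\end{proof}

Since elements of $\cA$ vanish at infinity, $A_1$ and $A$ tend to $1$ as $|\alpha|\to\infty$, uniformly on compact time intervals.

\subsection{The linearized equation}
Let $\bS$ be a regular solution on a compact interval, and let $\cL$ be the derivative of $\cF$ at $\bS(t)$. By a \emph{coefficient} we mean one of the functions $Z_\alpha$, $Y$, $f$, $U$, $b$, $A$, $\Theta$, or $(Z-z)^{-1}$ with $z$ near $X(\sD)$, or a product of their conjugates and derivatives. Each coefficient is a constant plus a function $g\in H^\infty$. If $\bS$ is analytic, these functions extend to a strip, and there is $\nu_0>0$ such that $e^{4\nu_0|\xi|}\hat g\in L^1\cap L^2$, uniformly in $t$.

\begin{lemma}\label{lin}
Let $\vartheta=Z_\alpha\bar Y$. There are coefficients $a_1,a_2,a_3$ such that $\cL=\cL_0+R$, where
\[
\cL_0\bv=\big(-bw_\alpha-\vartheta r+a_1w,\ \ -br_\alpha+iA\bar\vartheta w_\alpha+a_2w+a_3r,\ \ 0\big),
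\]
and $R$ is bounded from $H^{-1}\times H^{-1}\times\cB$ to $H^1\times H^1\times\cB$. If $\bS$ is analytic, then $R$ is bounded from $(e^{\nu_0|D|}L^2)^2\times\cB$ to $(e^{-\nu_0|D|}L^2)^2\times\cB$.
\end{lemma}

\begin{proof}
Write $\simeq$ for equality modulo operators with these mapping properties. Let $g$ be a coefficient and let $h$ be $w$, $r$ or a derivative of one of them. In $\Pi_+(gh)$ the input frequency $\xi'$ and the output frequency $\xi$ have opposite signs, so $|\xi-\xi'|=|\xi|+|\xi'|$. Hence
\[
\Pi_+(gh)\simeq0,\qquad \Pi_+(g\bar h)\simeq g\bar h .
\]
The variation of $F$ near $X(\sD)$ consists of integrals of $r$, $w$ and $w_\alpha$ against coefficients in $L^2$. All terms containing it, and all terms containing $x$, are therefore $\simeq0$.

Put $h=r+K'(Z)w$. We have $\delta U\simeq h$, $\delta Y=-Y^2w_\alpha$ and $\delta b\simeq Y\bar h+\bar Yh$. Thus
\[
\delta(\bar U-bZ_\alpha)\simeq-bw_\alpha-\vartheta h .
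\]
Next, $\delta\Theta\simeq(\dot K'(Z)+\bar UK''(Z))w+K'(Z)\bar h$. Since $U_\alpha=f_\alpha+Z_\alpha K'(Z)$, this gives $\delta A_1\simeq-2\Im(U_\alpha\bar h)=i(U_\alpha\bar h-\bar U_\alpha h)$. In the variation of the second equation, the factor multiplying $\bar h$ is $-Yf_\alpha+YU_\alpha-K'(Z)=0$. What remains is
\[
-br_\alpha+iA_1Y^2w_\alpha-(\bar Yf_\alpha+Y\bar U_\alpha)h-(\dot K'(Z)+\bar UK''(Z))w .
\]
Finally, $A_1Y^2=A\bar\vartheta$.
\end{proof}

\subsection{The quadratic terms}
The state $\bS+\bv$ solves \eqref{sys} if and only if $\bv_t=\cL\bv+\cN(\bv)$, where
\[
\cN(\bv)=\cF(\bS+\bv)-\cF(\bS)-\cL\bv+(0,0,V(X+x)-V(X)).
\]
By \eqref{holo}, the first two components of $\cL\bv$ and $\cN(\bv)$ are holomorphic. For $k\ge1$ and $0<\nu\le\nu_0$ define
\[
\|h\|_{(s)}=\|(1+|D|/k)^se^{\nu|D|}h\|,\qquad
\|\bv\|_s=\|\langle D\rangle^{1/2}w\|_{(s)}+\|r\|_{(s)}+\|x\|_\cB .
\]

\begin{lemma}\label{quad}
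Let $\bS$ be analytic. If $k\|\bv\|_2$ and $k\|\bv'\|_2$ are small enough, then
\begin{multline*}
\|\cN(\bv)-\cN(\bv')\|_{3/2}\lesssim k^2(\|\bv\|_2+\|\bv'\|_2)\|\bv-\bv'\|_{5/2}\\
+k^2(\|\bv\|_{5/2}+\|\bv'\|_{5/2})\|\bv-\bv'\|_2+\|x-x'\|_\cB .
\end{multline*}
\end{lemma}

\begin{proof}
The last term accounts for $V$. Let $|h|_*=\|e^{\nu|\xi|}\hat h\|_{L^1}+\|h\|$. The Cauchy--Schwarz inequality gives $|h|_*\lesssim\sqrt k\|h\|_{(1)}$. Consequently
\begin{equation}\label{sizes}
\begin{aligned}
|w|_*+|w_\alpha|_*+|r|_*+\|x\|_\cB&\lesssim k\|\bv\|_2,& |r_\alpha|_*&\lesssim k^{3/2}\|\bv\|_2,\\
\|w\|_{(2)}+\|w_\alpha\|_{(2)}+\|r\|_{(2)}+\|x\|_\cB&\lesssim k^{1/2}\|\bv\|_{5/2},& \|r_\alpha\|_{(3/2)}&\lesssim k\|\bv\|_{5/2}.
\end{aligned}
\end{equation}
Expand $(Z_\alpha+w_\alpha)^{-1}$, $(Z+w-X-x)^{-1}$ and the quotient in \eqref{Kdot} in geometric series. Then $\cF(\bS+\bv)$ becomes a series of multilinear terms in $w,w_\alpha,r,r_\alpha,x$. They are formed by products, conjugation, the projections $\Pi_\pm$, multiplication by coefficients, and the integrals defining $F$, $K$ and $\dot K$. The factor $r_\alpha$ occurs only in the second component, and at most once in each term.

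We have $e^{\nu|\xi|}\le e^{\nu|\xi'|}e^{\nu|\xi-\xi'|}$, and $(1+|\xi|/k)^s$ is subadditive up to a constant. By Young's inequality on the Fourier side, the homogeneous part of degree $n$, with arguments $h_1,\dots,h_n$, is therefore bounded in $\|\cdot\|_{(s)}$ by
\[
C^n\sum_i\|h_i\|_{(s)}\prod_{l\ne i}|h_l|_*,\qquad 0\le s\le2 .
\]
Here a factor $x$ is always measured in $\cB$. The same bound holds for the third component in $\cB$.

For the first component we use $\|\langle D\rangle^{1/2}h\|_{(3/2)}\lesssim\sqrt k\|h\|_{(2)}$. By \eqref{sizes}, a quadratic term costs $k^{1/2}\cdot k\cdot k^{1/2}=k^2$. In the second component the worst terms contain $r_\alpha$, and they cost $k\cdot k$ or $k^{3/2}\cdot k^{1/2}$. Every further factor contributes $Ck\|\bv\|_2\le\frac12$. Writing differences as telescoping sums and summing over $n\ge2$ proves the lemma.
\end{proof}

\section{Uniqueness across the transition}\label{unique}

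\begin{proposition}\label{uniq}
Let $\bS$ be a regular solution on $[0,T']$ such that $D_tA_1<0$ wherever $A_1=0$. Then $\bS$ is the only regular solution on $[0,T']$ with its initial value.
\end{proposition}

\begin{proof}
Let $\bS+\bv$ be another one. After a translation in time, it suffices to show that $\bv(0)=0$ implies $\bv=0$ on some interval $[0,\delta)$.

\smallskip
\noindent\underline{The difference equation.} Put
\[
u=\bar\vartheta w,\qquad y=-r,\qquad n=\|w\|+\|r\|_{H^{-1}}+\|x\|_\cB .
\]
The map $\cF$ is $C^2$ from $H^2\times H^2\times\cB$ to $H^1\times H^1\times\cB$, and $\|h\|_{H^2}^2\le\|h\|_{H^{-1}}\|h\|_{H^5}$. Both solutions are regular, so $\cN(\bv)=O(n)$ in $H^1\times H^1\times\cB$ for small $t$. Lemma \ref{lin} now gives
\begin{gather*}
D_tu=y+e_1,\qquad D_ty=-A|D|u+e_2,\qquad\|x_t\|_\cB\lesssim n,\\
\|e_1\|\lesssim n,\qquad\|e_1\|_{H^{1/2}}\lesssim\|u\|_{H^{1/2}}+n,\qquad\|e_2\|\lesssim n+\|y\| .
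\end{gather*}
Estimating $u$ in $L^2$ and $y$ in $H^{-1}$, and using Gronwall's inequality, we obtain
\begin{equation}\label{nbound}
n(t)\lesssim\int_0^t\|y\|\,dt' .
\end{equation}

\noindent\underline{An indefinite energy.} By the hypothesis and compactness, $D_tA\le-2c_0+\kappa_0A^2$ for some $c_0,\kappa_0>0$. For a constant $\kappa$ to be chosen, set
\[
\phi=1-\kappa tA,\qquad g=|D|^{1/2}u,\qquad E=\int\phi|y|^2+\phi A|g|^2\,d\alpha .
\]
We take $\delta$ so small that $\frac12\le\phi\le2$ on $[0,\delta]$. We have $D_tg=|D|^{1/2}y+e_3$ with $\|e_3\|\lesssim\|g\|+n$. Moreover $D_t(\phi A)=D_tA-\kappa A^2+O(\kappa t)$, and the operator $[|D|^{1/2},\phi A]|D|^{1/2}$ is bounded on $L^2$. Hence
\[
E'\le\int\big(D_tA-\kappa A^2+C\kappa t\big)|g|^2\,d\alpha+C_0\|Ag\|(\|g\|+n)+C_\kappa(\|y\|^2+n^2),
\]
where $C_0$ is independent of $\kappa$. Fix $\kappa$ large, and then take $\delta$ small. The first term absorbs all terms containing $g$, and \eqref{nbound} yields
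\begin{equation}\label{Ebound}
E(t)\le C\int_0^t\|y\|^2\,dt' .
\end{equation}

\noindent\underline{A weighted virial estimate.} Let $\Phi=\int\phi|u|^2$, $G=\Re\int\phi y\bar u$ and $M=\int\phi|y|^2$. Then
\begin{equation}\label{virial}
\Phi'=2G+O(n^2),\qquad G'=2M-E+O(n^2+n\|y\|).
\end{equation}
Put $s=t+\delta$, and for $\tau\ge2$ write $[h]_j=\int_0^\delta s^{j-2\tau}h\,dt$. We denote by $\mathrm{bd}$ boundary terms at $t=\delta$, which are bounded by $C_\delta\tau(2\delta)^{-2\tau}$. There are no boundary terms at $t=0$. Integrating \eqref{virial} by parts gives
\begin{align*}
[G]_0&=\tau[\Phi]_{-1}+O([n^2]_0)+\mathrm{bd},\\
2[M]_1&=(2\tau-1)[G]_0+[E]_1+O([n^2+n\|y\|]_1)+\mathrm{bd}.
\end{align*}
Since $\int\phi|y-\tau u/s|^2\ge0$, we also have $[M]_1-2\tau[G]_0+\tau^2[\Phi]_{-1}\ge0$. With the first identity, this gives $\tau[G]_0\le[M]_1+C\tau[n^2]_0+\mathrm{bd}$. Inserting this in the second identity,
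\[
\tau^{-1}[M]_1\le C\tau[n^2]_0+[E]_1+C[n^2+n\|y\|]_1+\mathrm{bd}.
\]
The operator $h\mapsto\int_0^th$ has norm at most $C\delta/\tau$ on $L^1(s^{1-2\tau}dt)$ and on $L^2(s^{1-2\tau}dt)$. By \eqref{nbound} and \eqref{Ebound}, the right side is therefore at most $C\delta\tau^{-1}[M]_1+\mathrm{bd}$, with $C$ independent of $\delta$ and $\tau$. For small $\delta$ we conclude that $[M]_1\le C_\delta\tau^2(2\delta)^{-2\tau}$. Letting $\tau\to\infty$ shows that $y=0$ on $[0,\delta)$. Then $n=0$ by \eqref{nbound}.
\end{proof}

\section{Curvature blow-up: proof of Theorem \ref{main}}\label{blowup}

\subsection{Admissible solutions}
We first fix some parameters from $\bS^0$. Let $\gamma>0$ be the maximum of $-D_tA(t_0,\cdot)$ over the zeros of $A(t_0,\cdot)$, attained at $\alpha_0$. Let $\alpha_0(t)$ be the integral curve of $b$ through $(t_0,\alpha_0)$. Since $A(t_0,\cdot)\ge0$, integration along the flow of $b$ shows that both $\sup_\alpha(-A(t,\alpha))$ and $-A(t,\alpha_0(t))$ equal $(\gamma+o(1))(t-t_0)$ as $t\downarrow t_0$.

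Fix $L>\sup|b_\alpha|$. Take $T>t_0$ so close to $t_0$ that the following hold: the two $o(1)$ terms are smaller than $0.01\gamma$ in modulus on $(t_0,T]$; $L(T-t_0)\le0.009$; and $D_tA_1<0$ at all zeros of $A_1$ in $[0,T]\times\R$. For $t_1\in(t_0,T)$ set
\[
\sigma(t)=1.01\sqrt{\gamma(\max\{t,t_1\}-t_0)},\qquad y_0=\alpha_0(t_1).
\]
Since $\sigma(t_1)\to0$ as $t_1\downarrow t_0$, we can fix $t_1$ such that
\begin{equation}\label{t1}
4e^{Lt_1}t_1\sigma(t_1)\le\int_{t_1}^T\sigma\,dt .
\end{equation}

For any $\bS\in C([0,T];\cU)$, let $\chi(t,y)$ be the flow of its coefficient $b$, with $\chi(t_1,y)=y$. We call $\bS$ \emph{admissible} if
\begin{itemize}
\item[(A1)] $-A<\sigma^2$ and $|b_\alpha|<L$ on $[0,T]\times\R$;
\item[(A2)] $-A(t,\chi(t,y_0))>(0.98\,\sigma(t))^2$ on $[t_1,T]$;
\item[(A3)] $A_1(0,\cdot)>0$, and $D_tA_1<0$ wherever $A_1=0$.
\end{itemize}
The solution $\bS^0$ is admissible. By Lemma \ref{cont}, admissibility is an open condition in $C([0,T];\cU)$. It implies that $0.99\le\chi_y\le1.01$ for $t\in[t_1,T]$.

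In \S\S\ref{energy}--\ref{onestep}, $\bS$ is a fixed admissible analytic solution and $k$ is large.

\subsection{Energy estimates}\label{energy}
Let $I$ be $[t_1,T]$ or $[0,t_1]$. On these two intervals define, respectively,
\[
\rho(t)=0.4\int_t^Te^{L(s-t)}\sigma(s)\,ds,\qquad\rho(t)=0.4\int_0^te^{L(t-s)}\sigma(s)\,ds .
\]
In both cases $\rho$ decreases at the rate $0.4\sigma+L\rho$ as $t$ moves away from $t_1$. We use the norms of Lemma \ref{quad} with
\[
\nu(t)=\frac1k+\frac{\rho(t)}{\sqrt k},\qquad\text{and we put}\qquad\Lambda(t)=e^{2k\nu(t)}\ge1,
\]
\[
\tn{\bu}=\sup_I\Lambda\|\bu\|_2+k^{1/4}\big\|\Lambda\|\bu\|_{5/2}\big\|_{L^2(I)} .
\]

\begin{lemma}\label{linest}
For large $k$, the problem $\bu_t=\cL\bu+\bh$ on $I$, with $\bu(t_1)$ given, has a unique solution with $\tn\bu<\infty$ whenever the right side below is finite. It satisfies
\[
\tn\bu\lesssim\Lambda(t_1)\|\bu(t_1)\|_2+k^{-1/4}\big\|\Lambda\|\bh\|_{3/2}\big\|_{L^2(I)} .
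\]
\end{lemma}

\begin{proof}
We treat $I=[t_1,T]$. The other case is the same after reversing time. By (A1), the function $m_0=\max\{A,\sigma^2\}$ satisfies $|A-m_0|\le2\sigma\sqrt{m_0}$. Approximating it uniformly, we find a smooth $m>0$, independent of $\alpha$ for large $|\alpha|$, such that
\begin{equation}\label{symm}
|A-m|\le2.1\,\sigma\sqrt m .
\end{equation}
Let $\bu=(w,r,x)$, $j_0(\xi)=e^{\nu|\xi|}(1+|\xi|/k)^2$ and $j_1=\langle\xi\rangle^{1/2}j_0$. Define
\[
p=\Lambda\sqrt m\,\bar\vartheta\,j_1(D)w,\qquad q=\Lambda j_0(D)r .
\]

Let $H^s_k$ have the norm $\|(1+|D|/k)^sh\|$. Call an operator \emph{negligible} if it maps $H_k^{1/2}$ to $H_k^{-1/2}$ uniformly in $k$. This is the case if its Fourier kernel is bounded by $(1+|\xi'|/k)\,g(\xi-\xi')$ with $\langle\xi\rangle g\in L^1$. Since $\nu^2\lesssim1/k$, both $j=j_0$ and $j=j_1$ satisfy
\[
\frac{j(\xi)}{j(\xi')}=1+\nu(|\xi|-|\xi'|)+O\Big(\big(k^{-1}+\langle\xi'\rangle^{-1}\big)\langle\xi-\xi'\rangle^5e^{\nu|\xi-\xi'|}\Big).
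\]
If $\xi'<0$, then either $|\xi|-|\xi'|=\xi'-\xi$ or $|\xi'|\le|\xi-\xi'|$. Hence, for holomorphic $h$ and any coefficient $a$, both
\[
[j(D),b]h_\alpha-\nu b_\alpha|D|j(D)h\qquad\text{and}\qquad[j(D),a]\langle D\rangle^{1/2}h
\]
are negligible operators applied to $j(D)h$. Commuting $\sqrt m\,\bar\vartheta$ with $D_t$, $|D|$ or $|D|^{1/2}$ gives bounded operators. With $\mathcal G=\nu'(|D|+2k)-\nu b_\alpha|D|$, Lemma \ref{lin} therefore gives
\begin{align*}
D_tp&=\mathcal Gp-\sqrt m\,|D|^{1/2}q+e_1,\\
D_tq&=\mathcal Gq+\frac A{\sqrt m}|D|^{1/2}p+e_2,
\end{align*}
where $\|(e_1,e_2)\|_{H_k^{-1/2}}\lesssim\Lambda\|\bu\|_{5/2}+\Lambda\|\bh\|_{3/2}$.

Pair these equations with $p$ and $q$. Up to $O(\|p\|\|q\|)$, the off-diagonal terms add up to
\[
\Re\int\frac{A-m}{\sqrt m}\,|D|^{1/4}p\ \overline{|D|^{1/4}q}\,d\alpha .
\]
By \eqref{symm} and (A1), we get
\[
\frac12\frac d{dt}\|(p,q)\|^2\le\int\mathfrak s(\xi)\big(|\hat p|^2+|\hat q|^2\big)\,d\xi+C\Lambda^2\|\bu\|_{5/2}\big(\|\bu\|_{5/2}+\|\bh\|_{3/2}\big),
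\]
with the unitary Fourier transform and
\[
\mathfrak s(\xi)=\nu'(|\xi|+2k)+L\nu|\xi|+1.05\,\sigma|\xi|^{1/2}.
\]
Now $\nu'=-(0.4\sigma+L\rho)/\sqrt k$, and $0.4(|\xi|+2k)/\sqrt k\ge0.8\sqrt2\,|\xi|^{1/2}\ge1.13\,|\xi|^{1/2}$. It follows that
\[
\mathfrak s(\xi)\le-0.02\,\sigma\,\frac{|\xi|+2k}{\sqrt k}+\frac{L|\xi|}k\le-c\sqrt k\,(1+|\xi|/k)
\]
for large $k$. In the same way,
\[
\frac d{dt}\big(\Lambda\|x\|_\cB\big)\le-c\sqrt k\,\Lambda\|x\|_\cB+C\Lambda\|\bu\|_2+\Lambda\|\bh\|_{3/2}.
\]
Thus the derivative of $\|(p,q)\|^2+\Lambda^2\|x\|_\cB^2$ is at most $-c\sqrt k\,\Lambda^2\|\bu\|_{5/2}^2+Ck^{-1/2}\Lambda^2\|\bh\|^2_{3/2}$. This is the asserted estimate.

The same estimate holds uniformly for the operators $\theta\cL$, $0\le\theta\le1$. These operators are bounded from $\|\cdot\|_{5/2}$ to $\|\cdot\|_{3/2}$. For $\theta=0$ the problem is solved by integration in time. Existence now follows by the method of continuity, in the space where $\tn\bu<\infty$ and $\Lambda\|\bu_t\|_{3/2}\in L^2(I)$.
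\end{proof}

\subsection{A growing wave packet}
Set $\epsilon_k=k^{-13/8}$.

\begin{lemma}\label{beam}
For large $k$ there is $\beta=(\beta_1,\beta_2,0)$ on $[t_1,T]$, with spectrum in $[-1.05k,-0.95k]$, such that
\begin{gather}
\sqrt k\|\beta_1\|+\|\beta_2\|\lesssim\epsilon_k\exp\Big(-0.97\sqrt k\int_t^T\sigma\Big),\label{b1}\\
\Lambda\|\beta_t-\cL\beta\|_{3/2}\lesssim e^{-ck}.\label{b2}
\end{gather}
Moreover, on an interval $I_k$ of length comparable to $k^{-1/2}$,
\begin{equation}\label{b3}
\|\Im(Y\partial_\alpha^2\beta_1)(T)\|_{L^2(I_k)}\gtrsim k^{-1/8}.
\end{equation}
\end{lemma}

\begin{proof}
\underline{An exact local solution.} We solve the differential system $\bv_t=\cL_0\bv$ near the curve $\chi(t,y_0)$. Use the variable $y$ defined by $\alpha=\chi(t,y)$, in which $D_t$ becomes $\partial_t$. All coefficients are holomorphic in $y$ on a disc $|y-y_0|<4d$. The functions $A$, $\vartheta$ and $\chi_y$ are $C^1$ in $t$. Let
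\[
\varphi(y)=(y-y_0)-\tfrac i2(y-y_0)^2,\qquad g(t,y)=(-A\varphi'/\chi_y)^{1/2}.
\]
By (A2) we have $g(t,y_0)\ge0.97\sigma(t)$. For small $d$, the function $g$ is holomorphic on the disc and $\Re g\ge c$.

The substitution $w=k^{-1/2}\vartheta e^{-ik\varphi}q_1$, $r=e^{-ik\varphi}q_2$ leads to
\[
\partial_tq_1=-\sqrt k\,q_2+O(1)q,\qquad\partial_tq_2=-\sqrt k\,g^2q_1+k^{-1/2}\frac{iA}{\chi_y}\partial_yq_1+O(1)q .
\]
Put
\[
\Psi(t,y)=\int_{t_1}^tg(s,y)\,ds-\int_{t_1}^Tg(s,y_0)\,ds,\qquad
q=e^{\sqrt k\Psi}\Big(B_+\binom1{-g}+B_-\binom1g\Big).
\]
Then $B=(B_+,B_-)$ satisfies
\[
B_t=\operatorname{diag}(0,-2\sqrt k\,g)B+MB+k^{-1/2}M'B_y .
\]
The matrices $M$ and $M'$ are bounded and holomorphic in $y$, and $M=M_0+O(k^{-1/2})$ with $M_0$ independent of $k$.

Solve with $B(t_1)=(1,0)$ by iterating Duhamel's formula. The diagonal propagator has norm at most one. Using Cauchy's estimate $n$ times, each time on a radius smaller by $d/n$, we bound the $n$-th term on $|y-y_0|\le3d$ by $C^n(1+Cn/\sqrt k)^n/n!$. The sum is bounded uniformly for large $k$. So $B_y$ is bounded on $|y-y_0|\le2d$. The equations then show that, on this disc,
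\begin{equation}\label{Bpm}
B_-=O(k^{-1/2}),\qquad B_+=\exp\Big(\int_{t_1}^t(M_0)_{++}\Big)+O(k^{-1/2}).
\end{equation}

\noindent\underline{Localization.} Let $\psi$ be a smooth cutoff supported in $|y-y_0|<d$ and equal to $1$ for $|y-y_0|\le d/2$. Set $\beta^\flat=k^{1/4}\epsilon_k\psi(y)(w,r,0)$. For real $y$,
\[
\Re(-ik\varphi+\sqrt k\Psi)=-\tfrac k2(y-y_0)^2-\sqrt k\int_t^Tg(s,y_0)\,ds+O(\sqrt k|y-y_0|).
\]
Hence $\beta^\flat$ satisfies \eqref{b1}. The Sobolev norms of $\beta^\flat$ and $\beta_t^\flat$ are bounded by powers of $k$. Terms containing $\psi'$ are exponentially small, so $\|\beta^\flat_t-\cL_0\beta^\flat\|\lesssim e^{-ck}$.

Let $\Pi_k$ be the projection onto the frequencies $[-1.05k,-0.95k]$, and define $\beta=\Pi_k\beta^\flat$. For $\xi$ outside this band, $k+\xi\chi_y$ has a fixed sign and modulus at least $c(k+|\xi|)$, because $0.99\le\chi_y\le1.01$. Write the Fourier transform of $\beta^\flat$ as an integral in $y$, with phase $-ik\varphi(y)-i\xi\chi(t,y)$. At the point $y+ie$ the real part of this phase is
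\[
e\,(k+\xi\chi_y)-\tfrac k2(y-y_0)^2+O\big(e^2(k+|\xi|)\big).
\]
Deform the contour, taking for $e=e(y)$ a small fixed bump function supported in $\{\psi=1\}$, nonzero at $y_0$, whose sign is opposite to that of $k+\xi\chi_y$. The real part is then at most $-ck$ on the whole contour. So the Fourier transform of $\beta^\flat$ is $O(e^{-ck})$ outside the band. The same holds for $\beta^\flat_t$, which is a sum of terms of the same form. Interpolating with the polynomial Sobolev bounds, we get
\begin{equation}\label{tail}
\|\beta-\beta^\flat\|_{H^3}+\|\beta_t-\beta_t^\flat\|\lesssim e^{-ck}.
\end{equation}

It follows that $\|\beta_t-\cL_0\beta\|\lesssim e^{-ck}$. On the other hand, the spectrum of $\beta$ gives $\|e^{\nu_0|D|}(\beta_t-\cL_0\beta)\|\lesssim e^{2\nu_0k}$. By interpolation, $\|e^{\nu_1|D|}(\beta_t-\cL_0\beta)\|\lesssim e^{-ck}$ for some $\nu_1>0$ independent of $k$. Lemma \ref{lin} gives the same bound for $R\beta$. Since $\nu=O(k^{-1/2})$ and $\Lambda=e^{O(\sqrt k)}$, we obtain \eqref{b2}.

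\smallskip
\noindent\underline{The final time.} Let $t=T$ and $y=y_0+s/\sqrt k$ with $|s|\le1$, and let $I_k$ be the corresponding interval in $\alpha$. By \eqref{Bpm} and \eqref{tail},
\[
Y\partial_\alpha^2\beta_1=k^{7/4}\epsilon_k\,e^{-i\sqrt k\,s}\big(C_*e^{-s^2/2+\Psi_y(T,y_0)s}+o(1)\big),\qquad C_*\ne0,
\]
uniformly in $s$. By the Riemann--Lebesgue lemma, the imaginary part has norm comparable to $k^{3/2}\epsilon_k=k^{-1/8}$ in $L^2(I_k)$.
\end{proof}

\subsection{Adding one packet}\label{onestep}

\begin{proposition}\label{step}
Let $\bS$ be an admissible analytic solution on $[0,T]$. Let $T'<T$ and $N\in\mathbb N$. For large $k$ there is an analytic solution $\tilde\bS=\bS+\bv$ on $[0,T]$ such that:
\begin{itemize}
\item[(i)] $\sup_{t\le T}\|\bv\|_{\mathcal S}\lesssim k^{-1/8}$ and $\sup_{t\le T'}\|(w,r)\|_{H^N}\lesssim e^{-c\sqrt k}$;
\item[(ii)] at $t=t_1$ we have $x=0$, and $w,r$ have spectrum in $\{\xi\le-1\}$;
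\item[(iii)] $\sup_\alpha|\partial_\alpha\arg\tilde Z_\alpha(T,\alpha)|\gtrsim k^{1/8}$.
\end{itemize}
\end{proposition}

\begin{proof}
\underline{Forward from $t_1$.} On $[t_1,T]$ we look for $\bv=\beta+\bu$, where
\begin{equation}\label{rem}
\bu_t=\cL\bu+\cN(\beta+\bu)-(\beta_t-\cL\beta),\qquad\bu(t_1)=0 .
\end{equation}
Here $\rho\le0.41\int_t^T\sigma$, and $2.05\cdot0.41<0.97$. By \eqref{b1} and the spectrum of $\beta$,
\[
\Lambda^{1/2}\|\beta\|_{5/2}\lesssim\epsilon_k\exp\Big(2.05\sqrt k\,\rho-0.97\sqrt k\int_t^T\sigma\Big)\lesssim\epsilon_ke^{-c\sqrt k(T-t)} .
\]
If $\tn\bu\le\epsilon_k$, we therefore have
\begin{equation}\label{vsize}
\sup_t\Lambda^{1/2}\|\bv\|_2+k^{1/4}\big\|\Lambda^{1/2}\|\bv\|_{5/2}\big\|_{L^2}\lesssim\epsilon_k .
\end{equation}
In particular $k\|\bv\|_2\to0$, and Lemma \ref{quad} applies.

Let $\Gamma\bu$ solve \eqref{rem} with the nonlinear term evaluated at $\bu$. Lemmas \ref{quad} and \ref{linest}, together with \eqref{b2} and \eqref{vsize}, give
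\begin{align*}
\tn{\Gamma\bu}&\lesssim k^{3/2}\epsilon_k^2+k^{-1/2}\tn\bu+e^{-ck},\\
\tn{\Gamma\bu-\Gamma\bu'}&\lesssim\big(k^{3/2}\epsilon_k+k^{-1/2}\big)\tn{\bu-\bu'} .
\end{align*}
In the first line we split the weight $\Lambda$ equally between the two factors of the quadratic term. Since $k^{3/2}\epsilon_k=k^{-1/8}$, the map $\Gamma$ is a contraction of the ball $\tn\bu\le\epsilon_k$. Its fixed point satisfies
\begin{equation}\label{usize}
\tn\bu\lesssim k^{-1/8}\epsilon_k .
\end{equation}

\noindent\underline{Backward from $t_1$.} On $[0,t_1]$ we solve $\bv_t=\cL\bv+\cN(\bv)$ with $\bv(t_1)=\beta(t_1)$. For the weight on this interval, \eqref{t1} gives $\rho(t_1)\le0.1\int_{t_1}^T\sigma$. Hence
\[
\Lambda(t_1)\|\beta(t_1)\|_2\lesssim\epsilon_k\exp\Big(3.05\sqrt k\,\rho(t_1)-0.97\sqrt k\int_{t_1}^T\sigma\Big)\le\epsilon_ke^{-c\sqrt k}.
\]
The same contraction argument gives a solution with $\tn\bv\lesssim\epsilon_ke^{-c\sqrt k}$.

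\smallskip
\noindent\underline{Conclusion.} The two pieces agree at $t_1$, and (ii) holds. They form an analytic solution because $\nu\ge1/k$ throughout. By \eqref{sizes} and \eqref{vsize}, $\|\bv\|_{\mathcal S}\lesssim k^{3/2}\epsilon_k=k^{-1/8}$. For $t\le T'$ we have $\|\bv\|_2\lesssim e^{-c\sqrt k}$, since $\Lambda\ge e^{c\sqrt k}$ when $t_1\le t\le T'$. Also $\|(w,r)\|_{H^N}\lesssim k^N\|\bv\|_2$. This proves (i).

At time $T$, with $u_1$ the first component of $\bu$,
\[
\partial_\alpha\arg\tilde Z_\alpha=\Im(Y\partial_\alpha^2\beta_1)+\Im\Big(\tilde YZ_{\alpha\alpha}+(\tilde Y-Y)\partial_\alpha^2\beta_1+\tilde Y\partial_\alpha^2u_1\Big).
\]
The three terms in the last bracket are $O(k^{-1/4})$ in $L^2(I_k)$. The first is a bounded function on an interval of length $O(k^{-1/2})$. For the second, $|\tilde Y-Y|\lesssim k\epsilon_k$ and $\|\partial_\alpha^2\beta_1\|\lesssim k^{-1/8}$. For the third, $\|\partial_\alpha^2u_1\|\lesssim k^{3/2}\|\bu\|_2\lesssim k^{-1/4}$ by \eqref{usize}. By \eqref{b3}, the left side has norm at least $ck^{-1/8}$ in $L^2(I_k)$. This implies (iii).
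\end{proof}

\subsection{Proof of Theorem \ref{main}}
Choose $d_0\le\epsilon$ so that every path within distance $d_0$ of $\bS^0$, in the norm $\sup_t\|\cdot\|_{\mathcal S}$, is admissible. We construct analytic solutions $\bS^n$ and numbers $d_n\le d_{n-1}/4$ by induction.

Given $\bS^n$ and $d_n$, apply Proposition \ref{step} to $\bS^n$, with $k$ so large that the new solution $\bS^{n+1}$ satisfies
\[
\sup_{t\le T}\|\bS^{n+1}-\bS^n\|_{\mathcal S}\le\frac{d_n}2,\qquad
\sup_{t\le T_n}\|(W^{n+1}-W^n,f^{n+1}-f^n)\|_{H^{N+n}}\le\frac\epsilon{2^{n+1}},
\]
where $T_n=T-(T-t_0)/(n+2)$. By (iii) we may also require that the unit tangent $Z_\alpha/|Z_\alpha|$ of $\bS^{n+1}(T)$ has a difference quotient of modulus larger than $n+1$ at some pair of points. Choose $d_{n+1}$ so that the same is true of every state within distance $d_{n+1}$ of $\bS^{n+1}(T)$. Each $\bS^n$ lies within $d_0$ of $\bS^0$. So it is admissible, and the induction continues.

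The sequence converges in $C([0,T];\cU)$ to an admissible path $\bS$, which lies within $d_n$ of $\bS^n$ for every $n$. The convergence also holds in all Sobolev norms on compact subsets of $[0,T)$. By (ii), $X(t_1)=X^0(t_1)$. Hence $\bS$ is a regular solution on $[0,T)$, and (1) holds.

The unit tangent of $\bS(T)$ has arbitrarily large difference quotients. It depends continuously on $t\in[0,T]$ in the uniform norm, so its Lipschitz constant tends to $\infty$ as $t\uparrow T$. Since $|Z_\alpha|$ is bounded above and below, this proves (2). Finally, (A3) and Proposition \ref{uniq} show that any regular solution with the same data coincides with $\bS$ before $T$. By (2) it cannot be regular at $T$. This proves (3). \qed

\begin{remark}\label{mirror}
Suppose that there are two point vortices with $\lambda_1=-\lambda_2$, that $\bS^0$ is invariant under the reflection
\[
(W(\alpha),f(\alpha),z_1,z_2)\mapsto(-\bar W(-\alpha),-\bar f(-\alpha),-\bar z_2,-\bar z_1),
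\]
and that $\alpha_0\ne0$. Then $\bS$ can be chosen invariant too. In Proposition \ref{step}, add to $\beta$ its mirror image, which is exponentially small on $I_k$. The reflection preserves the equations and the norms, so the unique fixed points are invariant.
\end{remark}

\section{Loss of the Taylor sign: proof of Theorems \ref{pair} and \ref{smooth}}\label{examples}

\subsection{Concentrated vorticity}
We verify (H) for vorticity concentrated at a small scale $\delta$. Such vorticity evolves so fast that the surface hardly moves. We describe it by a rescaled variable $\Xi$ and a fast time $\tau=t/\delta^j$.

For a pair of strengths $\lambda,-\lambda$, take $j=1$, $z_{1,2}=z_0\mp\delta\zeta$ and $\Xi=(z_0,\zeta)$, and put $V_0(\Xi)=(i\lambda/(4\pi\bar\zeta),0)$. For smooth vorticity, take $j=2$, $X=z_0+\delta\Xi$ with $z_0=-i$, and $V_0=V$. In both cases \eqref{sys} becomes
\begin{equation}\label{fast}
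(W,f)_\tau=\delta^j\cF_\delta(W,f,\Xi),\qquad\Xi_\tau=V_0(\Xi)+\delta\,\mathcal G_\delta(W,f,\Xi).
\end{equation}
For smooth vorticity $\mathcal G_\delta=\bar F(X)$. For the pair,
\[
\mathcal G_\delta=\Big(\frac{\bar F(z_1)+\bar F(z_2)}2,\ \frac{\bar F(z_2)-\bar F(z_1)}{2\delta}\Big).
\]
The quotient in \eqref{Kdot} depends on $\Xi$ alone. Therefore $\cF_\delta$, $\mathcal G_\delta$ and $A_1$ are real analytic in $(\delta,W,f,\Xi)$ up to $\delta=0$.

At $\delta=0$ and $W=f=0$ we have $K=\Gamma/(2\pi i(z-z_0))$ and $\dot K=Q/(z-z_0)^3$, where
\[
\Gamma=\int d\mu,\qquad Q=\frac1{4\pi^2}\iint\frac{X-X'}{\bar X-\bar X'}\,d\mu\,d\mu' .
\]
For $z_0=-ih$, a partial fraction decomposition of $\bar KK'$ shows that $A_1$ reduces to
\begin{equation}\label{Ainf}
A^\infty=1+\frac{\Gamma^2}{8\pi^2h}\,\frac{\alpha^2-3h^2}{(\alpha^2+h^2)^2}-\frac2{h^3}\Re\frac Q{(1-i\alpha/h)^3}.
\end{equation}
The first two terms are the coefficient found in \cite[\S3.3]{Su20} for one point vortex. The last term records the shape of the vorticity, and it survives as $\delta\to0$.

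\begin{lemma}\label{base}
Let $\Xi^0$ solve $\Xi_\tau=V_0(\Xi)$ on $[0,\tau_*]$, with $z_0=-ih$ and $h>0$, and with $\Xi^0(0)$ smooth in case \textup{(S)}. Let $A^\infty$ be given by \eqref{Ainf} along $\Xi^0$. For small $\delta$, \eqref{fast} has an analytic solution on $[0,\tau_*]$ with data $(0,0,\Xi^0(0))$. The functions
\[
W,\qquad f,\qquad A_1-A^\infty,\qquad\delta^jD_tA_1-\partial_\tau A^\infty
\]
are $O(\delta)$ in every $H^N$, and $\Xi-\Xi^0=O(\delta)$. If $A^\infty$ satisfies \textup{(H)} with $\partial_\tau$ in place of $D_t$, at a time $\tau_0$, then the solution satisfies \textup{(H)} for small $\delta$, and $t_0/\delta^j\to\tau_0$.
\end{lemma}

\begin{proof}
Use the norms of Lemma \ref{quad} with $k=1$ and $\nu=\nu_1(2-\tau/\tau_*)$, where $\nu_1>0$ is small. Let $\mathcal E$ be the space of pairs $(W,f)$ with norm $\sup_\tau\|\cdot\|_2+\|\,\|\cdot\|_{5/2}\|_{L^2_\tau}$. Since $\nu$ decreases linearly, integration from $0$ to $\tau$ is bounded from $L^2_\tau(\|\cdot\|_{3/2})$ to $\mathcal E$.

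For $(W,f)$ in a small fixed ball of $\mathcal E$, solve the ordinary differential equation for $\Xi$. By Gronwall's inequality, $\Xi-\Xi^0=O(\delta)$, and $\Xi$ is a Lipschitz function of $(W,f)$. Now expand $\cF_\delta$ around $(0,0,\Xi^0)$ as in the proof of Lemma \ref{quad}. This shows that it is bounded and Lipschitz from the ball to $L^2_\tau(\|\cdot\|_{3/2})$, uniformly in $\delta$. Because of the factor $\delta^j$, the first equation of \eqref{fast} defines a contraction, and its fixed point is $O(\delta)$.

The equations then give $(W,f)_\tau=O(\delta)$ in every $H^N$ and $\Xi_\tau-\Xi^0_\tau=O(\delta)$. The bounds on $A_1$ follow from its analytic dependence on $(\delta,W,f,\Xi)$.

For the last assertion, fix a small $\epsilon>0$. For small $\delta$, $A_1$ is positive for $\tau\le\tau_0-\epsilon$ and negative somewhere at $\tau_0+\epsilon$. Its zeros at the first time when it vanishes are close to those of $A^\infty(\tau_0,\cdot)$. So $D_tA_1<0$ there.
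\end{proof}

\subsection{Proof of Theorem \ref{pair}}
Start from $z_0=-iH$ and $\zeta=1$. Then $\zeta\equiv1$, $h=H-\lambda\tau/4\pi$, $\Gamma=0$ and $Q=-\lambda^2/2\pi^2$. Thus
\[
A^\infty=1+\frac{\lambda^2}{\pi^2h^3}\,\frac{1-3s^2}{(1+s^2)^3},\qquad s=\frac\alpha h .
\]
The minimum in $\alpha$ is $1-\lambda^2/(4\pi^2h^3)$, attained exactly at $\alpha=\pm h$. It first vanishes when $h=h_*$, and $\partial_\tau A^\infty<0$ at the two zeros. Apply Lemma \ref{base} on an interval that ends when $h=h_*/2$. The resulting solution is symmetric by the uniqueness of the fixed point, and it satisfies (H) with $\alpha_0$ close to $\pm h_*$. Theorem \ref{main} and Remark \ref{mirror} complete the proof. \qed

\subsection{Proof of Theorem \ref{smooth}}
Let $\mu=\omega_0\,dy$ with $\omega_0\in C_c^\infty(\R^2)$, and let $\Xi^0(0)$ be the identity. Then $\Xi^0$ is the flow of the Euler equations in the plane with initial vorticity $\omega_0$. Write $Q(\omega_0)$ and $\dot Q(\omega_0)$ for the values of $Q$ and $dQ/d\tau$ at $\tau=0$. If $u$ is the velocity generated by $\omega_0$, then
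\begin{equation}\label{Qdot}
\dot Q(\omega_0)=\frac1{4\pi^2}\iint\nabla\Big(\frac z{\bar z}\Big)(y-y')\cdot\big(u(y)-u(y')\big)\,\omega_0(y)\omega_0(y')\,dy\,dy' .
\end{equation}
So $Q$ is quadratic and $\dot Q$ is cubic in $\omega_0$. A rotation by the angle $\theta$ multiplies both by $e^{2i\theta}$. Replacing $\omega_0(y)$ by $\omega_0(\bar y)$ sends $(Q,\dot Q)$ to $(\bar Q,-\overline{\dot Q})$.

\begin{lemma}\label{shape}
\textup{(a)} There is $\omega_0\in C_c^\infty$ with $\int\omega_0=0$, $Q(\omega_0)=0$ and $\dot Q(\omega_0)>0$.

\textup{(b)} There is a nonnegative $\omega_0\in C_c^\infty$ with $Q(\omega_0)>0$ and $\Re\dot Q(\omega_0)>0$.
\end{lemma}

\begin{proof}
(a) Along an Euler flow, $\frac d{d\tau}\int y^2\omega\,dy=2\pi iQ$, where $y^2$ is the complex square, while $\int|y|^2\omega\,dy$ is conserved. For $\omega\ge0$ it follows that $Q$ cannot be a nonzero constant in time. A nonnegative vorticity concentrated near a segment has $Q\ne0$. Following its evolution, we find $\omega_1\in C_c^\infty$ with $\dot Q(\omega_1)\ne0$. Put
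\[
\omega_0(y)=\sum_{n=0}^3(-1)^n\omega_1(i^{-n}y-\ell).
\]
Then $\omega_0(iy)=-\omega_0(y)$, so $\int\omega_0=0$ and $Q(\omega_0)=0$. Each of the four pieces has the same value of $\dot Q$. As $\ell\to\infty$, their interactions in \eqref{Qdot} tend to zero. Indeed, the kernel is $O(1/\ell)$ between different pieces, and the velocity induced on one piece by the others has gradient $O(\ell^{-2})$. Thus $\dot Q(\omega_0)\to4\dot Q(\omega_1)\ne0$. A rotation makes it positive.

(b) Evolving the vorticity from (a) for a short time gives some $\omega$ with $\Re(\bar Q\dot Q)\ne0$. Write $\omega=\omega_+-\omega_-$ with nonnegative $\omega_\pm\in C_c^\infty$. The value of $\Re(\bar Q\dot Q)$ at $a\omega_++a'\omega_-$ is a nonzero polynomial in $(a,a')$. So it is nonzero for some $a,a'>0$. Rotate this vorticity to make $Q>0$, and reflect it if necessary to make $\Re\dot Q>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}\textup{(a)}]
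Use the vorticity $M\omega_0$, with $\omega_0$ from Lemma \ref{shape}(a). This replaces $Q(\tau)$ by $M^2Q(M\tau)$. In the variable $s=M^3\tau$, as $M\to\infty$,
\[
A^\infty\to1-2s\,\dot Q(\omega_0)\Re(1-i\alpha)^{-3},
\]
together with the $s$-derivative, uniformly for bounded $s$. The limit satisfies (H), with a single first zero at $\alpha=0$. By the last paragraph of the proof of Lemma \ref{base}, so does $A^\infty$ for some large $M$, which we fix.

Lemma \ref{base} gives a solution $\bS^0$ satisfying (H). At $t=0$ it has $W=f=0$. Also $U$ and $A_1-1$ are $O(\delta)$ in every $H^N$ at that time, because $\Gamma=Q(0)=0$. The norms $\|\omega\|_{L^1}$ and $\|K\|_{L^2(\R^2)}$ at $t=0$ are finite and independent of $\delta$. The scaling $(z,t)\mapsto(\ell z,\sqrt\ell\,t)$ preserves \eqref{euler} and multiplies both norms by $\ell^{3/2}$. Take $\ell$ small, then $\delta$ small, and apply Theorem \ref{main} to the rescaled solution. This gives all assertions except the bound on $\|v\|_{L^2}$.

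For that bound, note first that $\|K\|_{L^2(\R^2)}^2=-\frac1{2\pi}\iint\log|X-X'|\,d\mu\,d\mu'$ is continuous in $X$. By conformal invariance, $\|F\|_{L^2(\Omega)}$ is a constant multiple of $\|fZ_\alpha\|_{\dot H^{-1/2}}$. Let $G(z)=-\frac1{2\pi i}\int X_t(z-X)^{-1}d\mu$, so that $G'=\dot K$. By \eqref{holo},
\begin{equation}\label{flux}
(fZ_\alpha)_t=\partial_\alpha\Big(fW_t+iW-\Pi_-\big(|U|^2+2\Re G(Z)\big)\Big).
\end{equation}
By Proposition \ref{step}(ii), the difference $fZ_\alpha-f^0Z_\alpha^0$ at time $t_1$ has spectrum in $\{\xi\le-1\}$. Integrate \eqref{flux} over $[0,t_1]$ for both solutions and subtract. Since $f^0(0)=0$, we find that $fZ_\alpha(0)$ is as small as we like in $\dot H^{-1/2}$, provided that $\bS$ is close to $\bS^0$ in Sobolev norms on $[0,t_1]$. This can be arranged by Proposition \ref{step}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}\textup{(b)}]
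Use the vorticity $M\omega_0$, with $\omega_0$ from Lemma \ref{shape}(b), and let $\Gamma_0=\int\omega_0$. By \eqref{Ainf}, $A^\infty(0,\cdot)$ attains its minimum only at $\alpha=0$, and
\[
A^\infty(0,0)=1-M^2\Big(\frac{3\Gamma_0^2}{8\pi^2}+2Q(\omega_0)\Big),\qquad\partial_\tau A^\infty(0,0)=-2M^3\Re\dot Q(\omega_0)<0 .
\]
Fix $M$ slightly below the value at which $A^\infty(0,0)=0$. Then $A^\infty(0,\cdot)\ge2c$ for some $c>0$. By continuity, $A^\infty$ first vanishes at a small positive time and near $\alpha=0$, where $\partial_\tau A^\infty<0$. So (H) holds. The circulation $\lambda=M\Gamma_0$ satisfies $\lambda^2<8\pi^2/3$, because $A^\infty(0,0)>0$ and $Q(\omega_0)>0$.

For each small $\delta$, apply Lemma \ref{base}, and then Theorem \ref{main} with $N\ge1/\delta$ and $\epsilon$ sufficiently small. The Jacobian of $X$ is independent of time and equals $\delta^2$ at $t=t_1$. This gives $0\le\omega\le C\delta^{-2}$. The other assertions follow from Lemma \ref{base} and Theorem \ref{main}.
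\end{proof}

\end{document}
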